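\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newcommand{\BB}{{\bf B}}
\newcommand{\CC}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\FF}{{\bf F}}
\newcommand{\SSS}{{\mathfrak S}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\LL}{{\mathcal L}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent{\it #1:} }{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{A Non-Geodesic Holomorphic Embedding between Quotients of $\BB^2$ and $\BB^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\BB^n$ be the unit ball in $\CC^n$. A holomorphic map from $\BB^n$ into $\BB^N$ is called linear if it becomes $z\mapsto(z,0)$ after composition with automorphisms of the two balls. Proper maps with some boundary regularity are very rigid when the codimension is small. They are linear for $2\le n\le N\le 2n-2$, by the work of Webster [W79], Faran [Fa86] and Huang [Hu99]. Huang, Ji and Xu [HJX06] found a second range, $2n<N\le 3n-4$, in which no new rational map appears. Further gaps were obtained in [HJY14] and [GN21], and a proof of the full gap conjecture has been given in the preprint [WYZ26].

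The same rigidity question has a second classical form, in which boundary regularity is replaced by equivariance under a lattice. By a {\it ball quotient} we mean the quotient of $\BB^n$ by a torsion-free lattice in ${\rm Aut}(\BB^n)$, with its complex hyperbolic metric. In 1984 Siu [Si85] asked whether every holomorphic embedding between compact ball quotients is totally geodesic, provided that the source has dimension $n\ge2$. Equivalently, he asked whether its lift to the balls must be linear. Cao and Mok [CM90] proved this for $N\le 2n-1$, even for immersions, and To [To93] extended their theorem to proper immersions between ball quotients of finite volume.

Little is known for $N\ge 2n$. Du [Du26] proves total geodesy when the normal bundle is a sum of line bundles, and he records that he knows no non-geodesic immersion with compact source. A rigidity theorem for equivariant proper maps with H\"older boundary values is proved in [HPS26]. Non-geodesic maps between ball quotients do occur in [Tol03], [De11] and [DeM22], but they are branched or they lower the dimension.

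In this paper we show that this rigidity fails for embeddings between ball quotients of finite volume, even when the source is compact.

\begin{theorem}\label{main}
There are a compact ball quotient $X$ of dimension two, an arithmetic ball quotient $Y$ of dimension five, and a holomorphic embedding $X\hookrightarrow Y$ which is not totally geodesic. More precisely:

(i) The restriction of $K_Y$ to $X$ is numerically equivalent to $\frac12K_X$. (For a totally geodesic surface it would be $2K_X$.)

(ii) $X$ lies in no totally geodesic complex submanifold of $Y$ of positive codimension.
\end{theorem}

Passing to universal covers, we obtain the following.

\begin{corollary}\label{cor}
There is a holomorphic immersion $F:\BB^2\to\BB^5$, equivariant under a cocompact lattice of ${\rm Aut}(\BB^2)$, whose image is a closed complex submanifold of $\BB^5$ contained in no hyperplane. In particular, $F$ is not equivalent to a map of the form $(F_0,0)$.
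\end{corollary}

Theorem \ref{main} falls short of Siu's problem as he posed it in one respect. The manifold $Y$ has finite volume but is not compact, and we do not settle the case where both manifolds are compact. Nor do we claim that $F$ is proper, so the conjecture on convex cocompact representations discussed in [HPS26] is not affected.

The example is explicit. The simple group of order $168$ permutes seven quadratic forms in three variables. Their values at a point are seven points of the complex line, and configurations of seven points form a five-dimensional ball quotient orbifold by Deligne--Mostow theory. We thus get a Veronese surface in that orbifold. Its preimage in $\BB^5$ is a union of smooth sheets, and as many as $27$ of them pass through one point. The main step is to separate these sheets in a finite cover. This is done by reducing the monodromy modulo $2$, where the Fano plane supplies an invariant subspace. A count of Chern numbers then shows that the resulting smooth surface is itself a ball quotient.

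Several ingredients are classical. The seven conics and their resolvent go back to Klein [Kl79]; see also [El99]. Polynomials of degree seven with monodromy $GL_3(\FF_2)$ are studied in [CC99]. The use of Chern numbers and of Yau's theorem is Hirzebruch's method [BHH87]. The ball quotient structure on the source is among those of [BHH87], [CHL05] and [De19], although we verify it directly. Moduli maps between hypergeometric ball quotients were used for the companion problem of Siu, on surjective maps, in [De11] and [DeM22].

Section 2 states the known results that we need, and Section 3 introduces the surface. Section 4 describes its sheets, and Section 5 studies the monodromy. The proof of Theorem \ref{main} is completed in Section 6.

\section{Notation and preliminaries}

Throughout, $\omega=e^{2\pi i/3}$. The notation $A\asymp B$ means that $A/B$ is bounded above and below by positive constants.

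\medskip\noindent{\bf Seven points on a line.}
Let $V=\{x\in\CC^7:\sum x_\nu=0\}$. We identify $V/\SSS_7$ with the space of polynomials $P(\xi)=\prod(\xi-x_\nu)$. The polynomials with distinct roots form an open set whose fundamental group is the braid group $Br_7$. Given an arc $e$ which joins two roots and avoids the others, and a branch of $P^{-1/6}$ along it, put
$$v_e=\int_eP(\xi)^{-1/6}\,d\xi .$$
This is a germ of a holomorphic function of $P$, homogeneous of degree $-1/6$ in $x$.

These germs generate a free $\ZZ[\omega]$-module $M$ of rank six. The edges of any tree embedded in $\CC$, with the roots as its vertices, give a basis. The group $Br_7$ acts on $M$ by analytic continuation. The half twist $\sigma_e$ along $e$ acts as a complex reflection of order three:
\begin{equation}\label{refl}
\sigma_ev=v+\phi_e(v)\,v_e,\qquad \phi_e(v_e)=\omega-1 .
\end{equation}
Here $\phi_e$ is a $\ZZ[\omega]$-linear form on $M$, and $\phi_e(v_f)=0$ when $f$ is disjoint from $e$. See [DM86] or [Lo07] for these facts.

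Let $\Omega$ be the complement in $\PP(V)$ of the seven points at which six coordinates agree. Let $\Gamma$ be the image of $Br_7$ in $PGL(M)$. The next theorem is the case of the weights $(1,1,1,1,1,1,1,5)/6$ in the theory of Deligne and Mostow.

\begin{theorem}[{[DM86], [Mo86], [Th98]; see also [Lo07]}]\label{DM}
The group $\Gamma$ is an arithmetic lattice in the automorphism group of a ball $\BB^5\subset\PP({\rm Hom}_{\ZZ[\omega]}(M,\CC))$. The multivalued map defined by the functions $v_e$ is inverse to a holomorphic map $\pi:\BB^5\to\Omega/\SSS_7$, which induces an isomorphism $\BB^5/\Gamma\cong\Omega/\SSS_7$. The map $\pi$ has ramification index three over the discriminant. It is unramified over the image of every point of $\Omega$ with trivial stabilizer in $\SSS_7$.
\end{theorem}

\noindent{\bf Shephard groups.}
Let $W_0$ be a Coxeter group of type $A_1$, $A_2$, $B_2$ or $A_3$, acting on $\CC^r$ by its reflection representation. Let $\widehat W_0$ be the quotient of its Artin group by the cubes of the generators. This is a finite complex reflection group on $\CC^r$, whose degrees are $m$ times those of $W_0$:
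\begin{center}
\begin{tabular}{c|cccc}
$W_0$&$A_1$&$A_2$&$B_2$&$A_3$\\ \hline
order of $\widehat W_0$&$3$&$24$&$72$&$648$\\
$m$&$3/2$&$2$&$3$&$3$
\end{tabular}
\end{center}
Moreover $\widehat A_2\cong SL_2(\FF_3)$.

By Orlik and Solomon [OS88], there is a weighted homogeneous isomorphism $\CC^r/\widehat W_0\cong\CC^r/W_0$ which matches the discriminants. Hence there is a Galois covering
\begin{equation}\label{psi}
\psi:\CC^r\to\CC^r/W_0
\end{equation}
with group $\widehat W_0$, which has ramification index three over the discriminant and is unramified elsewhere. By homogeneity,
\begin{equation}\label{size}
|s|\asymp|\eta|^m\quad\mbox{whenever $\psi(\eta)$ is the class of $s$.}
\end{equation}

\noindent{\bf Klein's group.}
Fix a root $a$ of $a^2-a+2=0$, so that $\bar a=1-a$ and $a\bar a=2$. On $\CC^3$ we use the coordinates $z_1,z_2,z_3$, and also
$$u_1=z_1+z_2,\qquad u_2=z_1-z_2,\qquad u_3=az_3 .$$
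Let $W$ be generated by the signed permutations of the $z_i$ and the signed permutations of the $u_i$. This is the unitary reflection group $G_{24}$. We use the following standard facts; see [Co76], [El99], [BHH87].

The degrees of $W$ are $4,6,14$, and $G=W/\{\pm1\}$ is isomorphic to $GL_3(\FF_2)$. There are $21$ reflections, and they map bijectively to the involutions of $G$. Their mirrors are
$$z_i=0,\qquad z_i\pm z_j=0,\qquad z_i\pm z_j\pm az_k=0 .$$
In $\PP^2$ the mirrors meet in $28$ triple points and $21$ quadruple points, and nowhere else. Each mirror contains four points of each kind. The group $G$ is transitive on the mirrors and on the points of each kind.

For $z\ne0$, let $W_z$ be the stabilizer of the vector $z$, and let $G_{[z]}$ be the stabilizer of the point $[z]\in\PP^2$. Then $W_z$ is trivial if $[z]$ is on no mirror. It has type $A_1$ at a general point of a mirror, type $A_2$ at a triple point, and type $B_2$ at a quadruple point.

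\section{The seven conics}

Consider the seven quadratic forms
\begin{equation}\label{q1}
0,\qquad (z_i\pm z_j)^2-a^2z_k^2\quad(\{i,j,k\}=\{1,2,3\}).
\end{equation}
Add $u_3^2$ to each of them. Using $z_3=\bar au_3/2$ and $1-a^2=\bar a^2+4=3-a$, we get the forms $u_1^2,u_2^2,u_3^2$ and
\begin{equation}\label{q2}
\frac{3-a}{4}(u_1^2+u_2^2+u_3^2)+\frac{\bar a}{2}(\epsilon_1u_2u_3+\epsilon_2u_1u_3+\epsilon_3u_1u_2),
\end{equation}
where $\epsilon_i=\pm1$ and $\epsilon_1\epsilon_2\epsilon_3=-1$.

Let $Q_1,\dots,Q_7$ be obtained from either list by subtracting its average, and put
$$x(z)=(Q_1(z),\dots,Q_7(z))\in V .$$
A {\it cluster} of $x\in V$ is a maximal set of indices on which the coordinates of $x$ agree.

\begin{lemma}\label{conics}
(a) The group $W$ permutes the $Q_\nu$, and this identifies $G$ with a subgroup of $\SSS_7$. Each reflection acts as a product of two disjoint transpositions. The supports of any two reflections have an even number of common elements.

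(b) For $\nu\ne\nu'$, exactly two reflections exchange $Q_\nu$ and $Q_{\nu'}$. The difference $Q_\nu-Q_{\nu'}$ is a product of linear forms defining their mirrors.

(c) The map $x$ induces an embedding of $\PP^2$ into $\Omega$. The sizes of the clusters of $x(z)$ are
$$1^7,\qquad (2,2,1,1,1),\qquad (3,3,1),\qquad (4,2,1),$$
according as $W_z$ is trivial or of type $A_1$, $A_2$, $B_2$.
\end{lemma}

\begin{proof}
The first list is invariant under signed permutations of the $z_i$, and the second under signed permutations of the $u_i$. So $W$ permutes the $Q_\nu$, and it does so transitively.

A transitive action of $GL_3(\FF_2)$ on seven elements is its action on the points, or on the lines, of the Fano plane. In either case it is doubly transitive, and the support of an involution is the complement of a line in a Fano plane. This proves (a).

By double transitivity, each of the $21$ pairs is exchanged by $21\cdot2/21=2$ reflections. The nonzero quadratic form $Q_\nu-Q_{\nu'}$ changes sign under both of them, so it vanishes on both mirrors. This proves (b).

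By (\ref{q2}), the differences of the $Q_\nu$ span all quadratic forms. Hence $x$ induces a Veronese embedding. The first two cluster types follow from (a) and (b).

At the triple point $u=(1,1,1)$, the second list takes the value $1$ three times, the value $(11-5a)/4$ three times, and the value $(3+3a)/4$ once. At the quadruple point $u=(1,0,0)$, it takes the value $1$ once, the value $0$ twice, and the value $(3-a)/4$ four times. This gives the other two types. In particular, the image lies in $\Omega$.
\end{proof}

Put $p_k=\sum_\nu Q_\nu^k$, $t=\prod_\nu Q_\nu$ and $P_z(\xi)=\prod_\nu(\xi-Q_\nu(z))$.

\begin{lemma}\label{invariants}
The ring of $W$-invariants is $\CC[p_2,p_3,t]$, and
\begin{equation}\label{P0}
P_z(\xi)=P_0(\xi)-t ,
\end{equation}
where the coefficients of $P_0$ depend only on $p_2$ and $p_3$. The induced map $\PP^2/G\to\Omega/\SSS_7$ is injective. If $\Sigma_x\subset\SSS_7$ is the stabilizer of the vector $x=x(z)$, then the stabilizer of the point $[x]$ is $\Sigma_xG_{[z]}$.
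\end{lemma}

\begin{proof}
At $z=(1,0,0)$, the values of (\ref{q1}) are a translate of $(-1,\bar a,\bar a,0,0,0,0)$. From this one finds $p_2=-2a$ and $p_3=\frac67(a-4)$ at that point. So $p_2$ and $p_3$ are nonzero, and they are basic invariants of degrees $4$ and $6$.

Every invariant of degree less than $14$ is therefore a polynomial in $p_2$ and $p_3$, which gives (\ref{P0}). At a common zero $z\neq0$ of $p_2$ and $p_3$ we have $P_z=\xi^7-t$ and $x(z)\ne0$, so $t\ne0$ there. Hence $t$ is a basic invariant of degree $14$.

It follows that $P_z$ determines the $W$-orbit of $z$. If $x(z')=\kappa\,\sigma x(z)$ with $\sigma\in\SSS_7$ and $\kappa\in\CC^*$, then $z'\in W\sqrt\kappa\,z$. This is the injectivity.

Finally, suppose that $\sigma x(z)=\kappa x(z)=x(\sqrt\kappa\,z)$. Then $\sqrt\kappa\,z=gz$ for some $g\in W$. The class of $g$ lies in $G_{[z]}$, and $g^{-1}\sigma\in\Sigma_x$.
\end{proof}

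We write $Z\subset\Omega/\SSS_7$ for the image of $\PP^2$. It is a compact irreducible surface with normalization $\PP^2/G$. We also write $C^\circ$ for the complement in $\CC^3/W$ of the image of the mirrors. By (\ref{P0}), $C^\circ$ is a family of polynomials with distinct roots.

\section{The sheets over the surface}

In this section we fix $z\ne0$, put $x=x(z)$, and fix a point $y\in\BB^5$ lying over $[x]$. Let the clusters of $x$ have sizes $k_1,\dots,k_l$. By Lemma \ref{conics}, $l\ge3$.

We first choose coordinates on $\PP(V)$ near $[x]$. Normalize a configuration by an affine map of $\CC$ so that the barycentres of the first two clusters are $0$ and $1$. As coordinates we take the deviations of the points of each cluster from its barycentre, together with the remaining $l-2$ barycentres. The deviations in the $i$-th cluster form a vector in the reflection representation of $A_{k_i-1}$, and $\Sigma_x$ is the product of these Coxeter groups.

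Applying (\ref{psi}) to each cluster, we obtain a smooth germ $\UU$ and a Galois covering
$$\UU\longrightarrow(\PP(V),[x])/\Sigma_x\quad\mbox{with group}\quad R=\prod_i\widehat A_{k_i-1}.$$

\begin{lemma}\label{chart}
The germs $\UU$ and $(\BB^5,y)$ are isomorphic over $\Omega/\SSS_7$.
\end{lemma}

\begin{proof}
The only elements of $\SSS_7$ which fix a hypersurface through $[x]$ pointwise are the transpositions in $\Sigma_x$. So both germs are smooth and finite over $\Omega/\SSS_7$, with ramification index three along each divisor over the discriminant, and index one along all other divisors.

Normalize an irreducible component of their fibre product. The result is unramified in codimension one over each of the two germs. A ball minus an analytic set of codimension two is simply connected, so both projections are isomorphisms.
\end{proof}

We identify the two germs from now on. Then $R$ is a subgroup of $\Gamma$ which fixes $y$. It is the monodromy group of the braids that move points only within their clusters.

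There is a similar chart for the source. On the affine chart $z+z^\perp$ of $\PP^2$, the group $W_z$ acts as its reflection representation, plus a trivial summand when its rank is less than two. So (\ref{psi}) gives a smooth two-dimensional germ $\VV$ and a Galois covering
$$\VV\longrightarrow(\PP^2,[z])/W_z\quad\mbox{with group}\quad\widehat W_z .$$

\begin{proposition}\label{sheets}
The map $(\PP^2,[z])/W_z\to(\PP(V),[x])/\Sigma_x$ lifts to a holomorphic embedding $\varphi:\VV\to\UU$. This lift is equivariant for an injective homomorphism $\widehat W_z\to R$, whose image $R_0$ is the monodromy group of the loops in $C^\circ$ near the class of $z$. The germ of $\pi^{-1}(Z)$ at $y$ is the union of the surfaces $g\varphi(\VV)$, $g\in R$.
\end{proposition}

\begin{proof}
{\it Existence of the lift.} By Lemma \ref{conics}(b), the preimage of the discriminant in $\VV$ is the union of the mirrors of $\widehat W_z$. The fundamental group of its complement is generated by conjugates of meridians.

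Such a meridian covers three times a half turn about a mirror of $W$. By Lemma \ref{conics}(a) and (b), that half turn produces the braid $\sigma\sigma'$, where $\sigma$ and $\sigma'$ are half twists of two disjoint pairs. Since $(\sigma\sigma')^3=1$ in $R$, the map lifts outside the mirrors. The lift is bounded, so it extends to a holomorphic map $\varphi$. By uniqueness of lifts, $\varphi$ is equivariant for a homomorphism $\widehat W_z\to R$ whose image is the local monodromy group $R_0$.

{\it The lift is an immersion.} This is clear when $W_z$ is trivial.

Suppose that $W_z$ has type $A_1$. Take linear coordinates $(s,s')$ in which the reflection is $s\mapsto-s$. Then $\VV$ has coordinates $(\eta,s')$ with $\eta^3=s^2$. The squared difference of either colliding pair is $s^2$ times a unit, so the corresponding component of $\varphi$ is $\eta$ times a unit. On $\eta=0$, the map $\varphi$ is given by the barycentres, and it is an immersion because $x$ embeds the mirror. Hence $d\varphi$ has rank two.

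Suppose that $W_z$ has type $A_2$ or $B_2$. We may assume that $u=(1,1,1)$ or $u=(1,0,0)$. Let $s\in z^\perp$ be the local coordinate. In the first case consider the cluster $u_1^2,u_2^2,u_3^2$. In the second case consider the cluster (\ref{q2}), whose deviations in the chart $u_1=1$ have linear parts $\frac{\bar a}{2}(\pm u_2\pm u_3)$. In both cases the vector $d$ of deviations satisfies $|d|\asymp|s|$.

Let $\eta$ be the coordinate on $\VV$, and let $\varphi_1$ be the component of $\varphi$ belonging to this cluster. The cluster has type $A_2$ in the first case and type $A_3$ in the second. The exponent $m$ is the same for $B_2$ and $A_3$, so in both cases (\ref{size}) gives
$$|\varphi_1(\eta)|^m\asymp|d|\asymp|s|\asymp|\eta|^m .$$
Thus $d\varphi_1(0)$ is injective.

So $\varphi$ is a germ of an embedding in all cases. As $\widehat W_z$ acts faithfully on $\VV$, the homomorphism $\widehat W_z\to R$ is injective.

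{\it The preimage of $Z$.} The preimage of $Z$ in $\Omega$ is the union of the translates $\sigma x(\PP^2)$, $\sigma\in\SSS_7$. By Lemma \ref{invariants}, a translate which passes through $[x]$ can be written with $\sigma\in\Sigma_x$. The preimage of these translates in $\UU$ is $R\varphi(\VV)$.
\end{proof}

The index of $R_0$ in $R$ is $3$, $24$ or $27$ when $W_z$ has type $A_1$, $A_2$ or $B_2$. We must now show that different cosets lead to different components in a suitable finite cover.

\section{The monodromy modulo two}

Put $\overline M=M/2M$. This is a vector space of dimension six over $\FF_4=\ZZ[\omega]/2$, and $\Gamma$ acts on the set of its subspaces.

We keep $z$, $y$, $R$ and $R_0$ as in Section 4. We take as base point a general point of $C^\circ$ close to the class of $z$, together with a point $y^*\in\varphi(\VV)$ over it. Let $\Lambda\subset\Gamma$ be the image of $\pi_1(C^\circ)$.

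\begin{proposition}\label{code}
There is a $\Lambda$-invariant subspace $\LL\subset\overline M$ whose stabilizer in $R$ is exactly $R_0$.
\end{proposition}

\begin{proof}
{\it Step 1: Generators.}
Let $\delta$ be the product of the squares of the $21$ linear forms defining the mirrors. It is a reduced equation for the image of the mirrors in $\CC^3/W$. By Lemma \ref{conics}(b), the discriminant of $P_0-t$ is a constant times $\delta^2$. Hence, up to a constant, $\delta$ is a monic cubic in $t$.

Fix $(p_2,p_3)$ at its value at the base point, and let $t^*$ be the value of $t$ there. Then $P_0$ has three critical values $b_1,b_2,b_3$, and two simple critical points lie over each of them. Join $t^*$ to $b_j$ by an arc $\gamma_j$, so that the three arcs meet only at $t^*$. Let $s_j$ be the loop which follows $\gamma_j$, turns once about $b_j$, and returns. Since $\delta$ is monic in $t$, the Zariski--van Kampen theorem shows that $s_1,s_2,s_3$ generate $\pi_1(C^\circ)$.

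The set $P_0^{-1}(\gamma_j)$ contains two disjoint arcs $e_j,e_j'$ which join roots of $P_0-t^*$. We call them the edges of {\it colour} $j$. The six edges form a tree on the seven roots, because the preimage of $\gamma_1\cup\gamma_2\cup\gamma_3$ is a tree. As a braid,
$$s_j=\sigma_{e_j}\sigma_{e_j'} .$$
The four endpoints of $e_j$ and $e_j'$ form the support of a reflection of $W$.

We adapt the arcs to $z$. Let $r$ be the rank of $W_z$. By Lemma \ref{conics}(c), we have $\sum(k_i-1)=2r$. So exactly $r$ of the critical values are close to $t(z)$. Call them $b_1,\dots,b_r$, and take $\gamma_1,\dots,\gamma_r$ in a small disc about $t(z)$.

The local form of the Zariski--van Kampen theorem shows that $s_1,\dots,s_r$ generate $R_0$. The $2r$ edges of these colours lie near the clusters, and they contain no cycle, so they form a spanning tree of each cluster. Each such tree is a path, since at most two colours occur and edges of equal colour are disjoint. Therefore the corresponding half twists generate $R$. They fix a nonzero vector of $M$, so we may regard $R$ as a group of linear maps of $M$.

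\medskip
{\it Step 2: The invariant subspace.}
Write $\zeta$ for the coordinate on the target of $P_0$. Choose a branch of $(\zeta-t^*)^{-1/6}$ along each $\gamma_j$, and pull it back by $P_0$ to define both $v_{e_j}$ and $v_{e'_j}$. We claim that for $j\ne k$ there is a sixth root of unity $c_{jk}$ with the following property. If $e$ has colour $j$ and $f$ has colour $k$, then
\begin{equation}\label{PL}
\phi_e(v_f)=\pm c_{jk}\ \mbox{ if $e$ and $f$ share a vertex,}\qquad\phi_e(v_f)=0\ \mbox{ otherwise.}
\end{equation}

Indeed, let $t$ run through the loop $s_j$. The arc $\gamma_k$ is dragged to a path which leaves $t^*$ along $\gamma_j$, turns about $b_j$, comes back close to $t^*$, and then follows $\gamma_k$. On the last part the branch of $(\zeta-t^*)^{-1/6}$ is unchanged. On both passages along $\gamma_j$ it is the chosen branch times one sixth root of unity $c_{jk}$.

Now lift this path by $P_0$. At an endpoint of $f$ which lies on an edge $e$ of colour $j$, the arc $f$ is prolonged by $e$. At any other endpoint nothing changes. The factor $c_{jk}$ was determined in the $\zeta$-plane, so it does not depend on $e$ or $f$. This proves (\ref{PL}).

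Modulo $2$ the signs in (\ref{PL}) disappear. Put
$$w_j=v_{e_j}+v_{e_j'}\in\overline M,\qquad \LL=\langle w_1,w_2,w_3\rangle .$$
For $j\neq k$, the sum $\phi_{e_j}(w_k)+\phi_{e_j'}(w_k)$ equals $c_{jk}$ times the number of common elements of two supports. This number is even by Lemma \ref{conics}(a). For $j=k$, both terms equal $\omega-1$. So $\phi_{e_j}$ and $\phi_{e_j'}$ restrict to the same linear form $\phi_j$ on $\LL$, and
$$s_jw=w+\phi_j(w)\,w_j\qquad(w\in\LL).$$
Thus $\LL$ is $\Lambda$-invariant.

The forms $\phi_1,\phi_2,\phi_3$ are linearly independent on $\LL$. Otherwise some nonzero vector would be fixed by $\pi_1(C^\circ)$. But the loop which rotates $x$ through the angle $2\pi$ lies in $C^\circ$, and by homogeneity it acts as the scalar $e^{-2\pi i/6}$. This scalar is not $1$ modulo $2$.

\medskip
{\it Step 3: The stabilizer.}
Let $H$ be the stabilizer of $\LL$ in $R$. It contains $R_0$, and we prove equality type by type. There is nothing to prove when $r=0$.

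\smallskip
{\it Type $A_1$.} Here $R$ is generated by $\sigma_{e_1}$ and $\sigma_{e_1'}$. The element $\sigma_{e_1}^i\sigma_{e_1'}^{i'}$ sends $w_1$ to $\omega^iv_{e_1}+\omega^{i'}v_{e_1'}$. This vector lies in $\LL$ only if $i\equiv i'\pmod 3$. Hence $H=R_0$.

\smallskip
{\it Type $A_2$.} Each of the two clusters of size three carries one edge of colour $1$ and one edge of colour $2$. Let $e=e_1$ and $f=e_2$ be those in the first cluster. Then $R=\widehat A_2\times\widehat A_2$, and $R_0$ is the diagonal. It is enough to show that $H_1=H\cap(\widehat A_2\times1)$ is trivial.

If $g\in H_1$ and $w\in\LL$, then $gw-w$ lies in $\LL\cap\langle v_e,v_f\rangle=0$. So $H_1$ acts trivially on $\LL$. Also $H_1$ is normalized by the diagonal, so it is normal in $\widehat A_2\cong SL_2(\FF_3)$. If it is nontrivial, it therefore contains the unique involution $\iota$ of that group. We show that $\iota$ acts nontrivially on $\LL$.

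Work in $M$, and put $\alpha=\phi_e(v_f)$ and $\beta=\phi_f(v_e)$. On $\langle v_e,v_f\rangle$ we have
$$\sigma_e=\begin{pmatrix}\omega&\alpha\\0&1\end{pmatrix},\qquad\sigma_f=\begin{pmatrix}1&0\\ \beta&\omega\end{pmatrix}.$$
The braid relation gives $\alpha\beta=-\omega$, and then $(\sigma_e\sigma_f\sigma_e)^2=-1$ on this plane. The same element is the identity on $\ker\phi_e\cap\ker\phi_f$. These two subspaces are complementary over $\CC$, because
$$(\omega-1)^2-\alpha\beta=-2\omega .$$
So this element is $\iota$, and $\iota v-v$ is $-2$ times the projection of $v$ to the plane.

By Cramer's rule, the coefficient of $v_e$ in $\iota v-v$ is
$$\omega^{-1}\big((\omega-1)\phi_e(v)-\alpha\,\phi_f(v)\big).$$
Modulo $2$, this form does not vanish on $\LL$, since $\phi_1$ and $\phi_2$ are independent. Hence $H_1$ is trivial and $H=R_0$.

\smallskip
{\it Type $B_2$.} After renumbering, the cluster of size four is the path $e_1,e_2,e_1'$, and the cluster of size two is $e_2'$. Since $[R:R_0]=648\cdot3/72=27$, the index $[R:H]$ divides $27$.

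The subspace $U=\langle v_{e_1},v_{e_2},v_{e_1'}\rangle$ of $\overline M$ is $R$-invariant, and $\LL\cap U$ is the line $\ell=\langle w_1\rangle$. So $H$ is contained in the stabilizer $H'$ of $\ell$. The element $\sigma_{e_2'}$ lies in $H'$. It does not lie in $H$, since it sends $w_2$ to $v_{e_2}+\omega v_{e_2'}$. Thus $[H':H]\ge3$.

The orbit of $\ell$ contains the three lines $\langle\omega^iv_{e_1}+v_{e_1'}\rangle$. By (\ref{PL}), it also contains a fourth line, spanned by
$$\sigma_{e_2}(\omega v_{e_1}+v_{e_1'})=\omega v_{e_1}+v_{e_1'}+c_{21}(\omega+1)v_{e_2}.$$
Thus $[R:H']\ge4$, and $[R:H]\ge12$. It follows that $[R:H]=27$, that is, $H=R_0$.
\end{proof}

The same generators show that the sheets are linearly full.

\begin{lemma}\label{full}
No nonzero element of $M\otimes\CC$ vanishes identically on $C^\circ$ near the base point.
\end{lemma}

\begin{proof}
The elements which vanish there form a subspace invariant under $\pi_1(C^\circ)$. Suppose that it is nonzero. No nonzero vector is fixed by all the $s_j$, because the rotation acts as $e^{-2\pi i/6}$. Applying a suitable $s_j-1$, we obtain a nontrivial linear relation on $C^\circ$ between $v_{e_j}$ and $v_{e_j'}$. Neither function vanishes identically, by the asymptotic formula below, so their ratio is constant.

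Let $e_j$ join $x_\nu$ to $x_{\nu'}$, and let $e_j'$ join $x_\mu$ to $x_{\mu'}$. As $t$ tends to $b_j$, the point approaches a mirror, and
$$|v_{e_j}|\sim c\,|x_\nu-x_{\nu'}|^{2/3}\prod_{\lambda\ne\nu,\nu'}|x_\lambda-x_\nu|^{-1/6}$$
with an absolute constant $c>0$. The same holds for $e_j'$. We may vary $(p_2,p_3)$ slightly. Hence the rational function
$$\left(\frac{x_\nu-x_{\nu'}}{x_\mu-x_{\mu'}}\right)^4\ \frac{\prod_{\lambda\ne\mu,\mu'}(x_\lambda-x_\mu)}{\prod_{\lambda\ne\nu,\nu'}(x_\lambda-x_\nu)}$$
has constant nonzero modulus on an open part of that mirror. It is therefore a nonzero constant on the whole mirror.

Using $W$, and exchanging the two edges if necessary, we may assume that the mirror is $u_2=u_3$ and that the pair $\nu,\nu'$ is $u_2^2,u_3^2$. At $u=(1,0,0)$, the first factor vanishes and the second has no pole, by (\ref{q2}). This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

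By Selberg's lemma, we can choose a torsion-free normal subgroup $\Gamma'\subset\Gamma$ of finite index which maps trivially to $PGL(\overline M)$. Put $Y=\BB^5/\Gamma'$. The map $Y\to\Omega/\SSS_7$ is finite, so the preimage of $Z$ in $Y$ is compact. Let $X$ be one of its irreducible components. The group $\Gamma/\Gamma'$ permutes these components transitively.

\medskip\noindent{\bf $X$ is a submanifold of $Y$.}
Let $Z^\circ\subset Z$ be the image of the points of $\PP^2$ with trivial stabilizer in $G$. By Lemma \ref{invariants} and Theorem \ref{DM}, the map $\pi$ is unramified over $Z^\circ$. The preimage of $Z^\circ$ in $\CC^3/W$ is a $\CC^*$-bundle over $Z^\circ$, and it is Zariski open in $C^\circ$. Hence the monodromy group of $\pi$ over $Z^\circ$ is $\Lambda$. It follows that, for $g\in\Gamma$, the points $y^*$ and $gy^*$ project to the same component of the preimage of $Z$ exactly when $g\in\Lambda\Gamma'$.

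Take any point of $X$. By Proposition \ref{sheets}, we may choose $z$, $y$ and $\varphi$ so that $y$ lies over this point and $\varphi(\VV)$ projects into $X$. Every other sheet at $y$ has the form $g\varphi(\VV)$ with $g\in R$. If it also projects into $X$, then $g\in\Lambda\Gamma'$. So $g$ preserves $\LL$, and Proposition \ref{code} gives $g\in R_0$. Then $g\varphi(\VV)=\varphi(\VV)$.

Since $\BB^5\to Y$ is a local isomorphism, the germ of $X$ at our point is the single smooth sheet $\varphi(\VV)$. Thus $X$ is a connected compact complex submanifold of $Y$.

\medskip\noindent{\bf $X$ is a ball quotient.}
The finite map $X\to Z$ lifts to the normalization of $Z$. Call the lift $\varpi:X\to\PP^2/G$, and let $D$ be its degree. Near each point over $[z]$, the map $\varpi$ is the composite
$$\VV\to(\PP^2,[z])/W_z\to\PP^2/G ,$$
whose local degree is $|\widehat W_z|\,|G_{[z]}|/|W_z|$. The $G$-orbit of $[z]$ has $168/|G_{[z]}|$ points. Additivity of the Euler characteristic therefore gives
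$$c_2(X)=\frac{D}{168}\sum_T\frac{|W_z|}{|\widehat W_z|}\,\chi(T).$$
Here $T$ runs over the four strata of $\PP^2$ given by the type of $W_z$, and $[z]$ is any point of $T$.

The triple and quadruple points number $28$ and $21$. The mirrors with these points removed have Euler characteristic $21(2-8)=-126$. The open stratum thus has Euler characteristic $3-49+126=80$. Hence
$$c_2(X)=\frac{D}{168}\left(80-126\cdot\frac23+28\cdot\frac6{24}+21\cdot\frac8{72}\right)=\frac{D}{168}\cdot\frac{16}{3}.$$

Let $\Delta$ be the image of the mirrors in $\PP^2/G$. The map $\varpi$ has ramification index three over $\Delta$, and it is ramified along no other divisor. So
$$K_X=\varpi^*\big(K_{\PP^2/G}+\tfrac23\Delta\big).$$
The map $\PP^2\to\PP^2/G$ has ramification index two along the $21$ mirrors, and along no other curve. If $h$ is the class of a line, the pull-back of $K_{\PP^2/G}+\frac23\Delta$ to $\PP^2$ is therefore
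\begin{equation}\label{KX}
-3h-21h+\tfrac43\cdot21h=4h .
\end{equation}
So $K_X$ is ample, and
$$c_1^2(X)=\frac{16D}{168}=3c_2(X).$$
By Yau's theorem [Y77], $X$ is a compact quotient of $\BB^2$.

\medskip\noindent{\bf $X$ is not totally geodesic.}
In the same way, $K_Y$ comes from a rational divisor class on $\Omega/\SSS_7$. Let $h_V$ be the hyperplane class of $\PP(V)$. There are $21$ hyperplanes $x_\nu=x_{\nu'}$, so the pull-back of this class to $\Omega$ is
$$-6h_V-21h_V+\tfrac43\cdot21h_V=h_V .$$
On the Veronese surface, $h_V$ restricts to $2h$. Comparing with (\ref{KX}), we find that $K_Y|_X$ is numerically equivalent to $\frac12K_X$. This is (i).

For a totally geodesic surface, the induced metric has the same holomorphic sectional curvature as $Y$. The Ricci forms are then in the ratio $6:3$, so that $K_Y|_X$ is numerically equivalent to $2K_X$. Hence $X$ is not totally geodesic.

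A totally geodesic complex submanifold of positive codimension lifts locally to a subset of a hyperplane section of $\BB^5$. The elements of $M\otimes\CC$ are the linear forms on the ambient projective space. So (ii) follows from Lemma \ref{full}. The proof of Theorem \ref{main} is complete. \hfill$\Box$

\medskip
\begin{proof}[Proof of Corollary \ref{cor}]
Lift the inclusion $X\subset Y$ to a map $F:\BB^2\to\BB^5$. It is an immersion, and it is equivariant under $\pi_1(X)$. Its image is a connected component of the preimage of $X$ in $\BB^5$, so it is a closed submanifold. By Lemma \ref{full}, this image lies in no hyperplane.
\end{proof}

\bigskip
\centerline{\bf References}
\medskip
{\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[BHH87] G. Barthel, F. Hirzebruch and T. H\"ofer, Geradenkonfigurationen und algebraische Fl\"achen, Vieweg, Braunschweig, 1987.

[CM90] H.-D. Cao and N. Mok, Holomorphic immersions between compact hyperbolic space forms, Invent. Math. 100, 49--61 (1990).

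[CC99] P. Cassou-Nogu\`es and J.-M. Couveignes, Factorisations explicites de $g(y)-h(z)$, Acta Arith. 87, 291--317 (1999).

[Co76] A. M. Cohen, Finite complex reflection groups, Ann. Sci. \'Ecole Norm. Sup. 9, 379--436 (1976).

[CHL05] W. Couwenberg, G. Heckman and E. Looijenga, Geometric structures on the complement of a projective arrangement, Publ. Math. IH\'ES 101, 69--161 (2005).

[DM86] P. Deligne and G. D. Mostow, Monodromy of hypergeometric functions and non-lattice integral monodromy, Publ. Math. IH\'ES 63, 5--89 (1986).

[De11] M. Deraux, Forgetful maps between Deligne--Mostow ball quotients, Geom. Dedicata 150, 377--389 (2011).

[De19] M. Deraux, Non-arithmetic lattices and the Klein quartic, J. Reine Angew. Math. 754, 253--279 (2019).

[DeM22] B. Deroin and J. March\'e, Toledo invariants of topological quantum field theories, arXiv:2207.09952.

[Du26] R. Du, Split normal bundles and rigidity of holomorphic immersions from compact ball quotients, arXiv:2610.24374.

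[El99] N. Elkies, The Klein quartic in number theory, in The Eightfold Way, MSRI Publ. 35, 51--101, Cambridge Univ. Press, 1999.

[Fa86] J. Faran, The linearity of proper holomorphic maps between balls in the low codimension case, J. Differential Geom. 24, 15--17 (1986).

[GN21] Y. Gao and S.-C. Ng, A hyperplane restriction theorem for holomorphic mappings and its application for the gap conjecture, arXiv:2110.07673.

[HPS26] K. Huang, J. Park, A. Skenderi, J. A. Srimurthy, R. Wen and A. Zimmer, Rigidity of proper holomorphic maps between balls with H\"older boundary regularity, arXiv:2602.05795.

[Hu99] X. Huang, On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions, J. Differential Geom. 51, 13--33 (1999).

[HJX06] X. Huang, S. Ji and D. Xu, A new gap phenomenon for proper holomorphic mappings from $\BB^n$ into $\BB^N$, Math. Res. Lett. 13 (2006), no. 4; arXiv:math/0605068.

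[HJY14] X. Huang, S. Ji and W. Yin, On the third gap for proper holomorphic maps between balls, Math. Ann. 358, 115--142 (2014).

[Kl79] F. Klein, \"Uber die Transformation siebenter Ordnung der elliptischen Funktionen, Math. Ann. 14, 428--471 (1879).

[Lo07] E. Looijenga, Uniformization by Lauricella functions: an overview of the theory of Deligne--Mostow, Progr. Math. 260, 207--244, Birkh\"auser, 2007; arXiv:math/0507534.

[Mo86] G. D. Mostow, Generalized Picard lattices arising from half-integral conditions, Publ. Math. IH\'ES 63, 91--106 (1986).

[OS88] P. Orlik and L. Solomon, Discriminants in the invariant theory of reflection groups, Nagoya Math. J. 109, 23--45 (1988).

[Si85] Y.-T. Siu, Some recent results in complex manifold theory related to vanishing theorems for the semipositive case, Arbeitstagung Bonn 1984, Lecture Notes in Math. 1111, 169--192, Springer, 1985.

[Th98] W. Thurston, Shapes of polyhedra and triangulations of the sphere, Geom. Topol. Monogr. 1, 511--549 (1998).

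[To93] W.-K. To, Total geodesy of proper holomorphic immersions between complex hyperbolic space forms of finite volume, Math. Ann. 297, 59--84 (1993).

[Tol03] D. Toledo, Maps between complex hyperbolic surfaces, Geom. Dedicata 97, 115--128 (2003).

[WYZ26] Z. Wang, C. Yue and X. Zhou, A proof of Ebenfelt's weak SOS conjecture, arXiv:2609.27665.

[W79] S. Webster, On mapping an $n$-ball into an $(n+1)$-ball in complex space, Pacific J. Math. 81, 267--272 (1979).

[Y77] S.-T. Yau, Calabi's conjecture and some new results in algebraic geometry, Proc. Nat. Acad. Sci. U.S.A. 74, 1798--1799 (1977).

}
\end{document}
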